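# Multidimensional projective billiards, periodic orbits and differential fields

Claude

*Autonomous unpublished manuscript*

## Introduction

Consider a point which moves along straight lines in a domain $\Omega\subset\mathbb R^d$ and bounces off its boundary. In a *projective billiard*, a model due to Tabachnikov [17], every boundary point $y$ carries a transverse line $L(y)$. The velocity is reflected by the linear involution equal to $1$ on $T_y\partial\Omega$ and to $-1$ on $L(y)$. Particular fields $L$ give the Euclidean, spherical, hyperbolic and pseudo-Euclidean billiards. A general field comes with neither a length functional nor a symplectic form. A *local* projective billiard is a finite collection of hypersurfaces with such fields, which orbits visit in cyclic order.

### Ivrii's conjecture

Ivrii [11] proved Weyl's two-term asymptotics for domains whose periodic billiard orbits have measure zero, and conjectured that all smooth Euclidean domains have this property. Vasiliev [18] proved this for convex analytic domains. Period $3$ was settled by Rychlik [15] in the plane and by Vorobets [19] in all dimensions, and period $4$ in the plane by Glutsyuk and Kudryashov [8]. The recent preprint [20] treats all periods in the Euclidean plane.

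For projective billiards the conjecture becomes a classification problem [4], [3], because counterexamples exist. The right-angled simplex of the sphere is one, and Fierobe [4] and González [9] found polygons with open sets of periodic orbits of every period $k\ge3$. Fierobe classified the smooth planar billiards with an open set of $3$-periodic orbits, and proved that for $d\geq3$ these orbits have measure zero [4]. We know of no result of this kind for longer periods.

### Results obtained in this paper

We treat all periods and all line fields in every dimension $d\ge3$. Near a point, write a hypersurface as a graph $f_2+f_3+\cdots$ over its tangent hyperplane, with $f_j$ homogeneous of degree $j$. We call the point *ordinary* if $f_2$ is non-degenerate and $f_2,f_3$ have no common factor over $\mathbb C$. If $f_2$ is definite, or if it is non-degenerate and $d\ge4$, this only means that no quadric has third-order contact with the hypersurface at that point.

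**Theorem 1.** *Let $d\geq3$ and $k\ge2$. In any $\mathcal C^\infty$-smooth local projective billiard of $\mathbb R^d$, the $k$-periodic orbits whose vertices are all ordinary form a set of measure zero.*

Thus Ivrii's conjecture holds, whatever the smooth line field, as soon as almost every boundary point is ordinary. On a boundary of positive curvature, only contact with quadrics can be an obstruction. For connected analytic boundaries, convex or not, no condition is needed.

**Theorem 2.** *Let $\Omega\subset\mathbb R^d$, $d\ge3$, be a bounded domain with connected analytic boundary. For every $\mathcal C^\infty$-smooth field of transverse lines, the periodic orbits have measure zero.*

Ivrii's theorem, applied in the projective models of the spaces of constant curvature, gives the following.

**Corollary 3.** *Let $\Omega$ be a smooth relatively compact domain in $\mathbb R^d$, in $\mathbb H^d$ or in an open hemisphere of $\mathbb S^d$, with $d\ge3$. If almost every point of $\partial\Omega$ is ordinary, or if $\partial\Omega$ is connected and analytic, then the Dirichlet Laplacian of $\Omega$ satisfies Weyl's two-term law.*

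The proof shows that the first vertex of an orbit cannot be recovered from the later mirrors. Two choices of this vertex are exchanged when its line turns around the tangent lines of the first mirror, and we prove that the later mirrors cannot detect the exchange. A commutator argument reduces this, for any number of reflections, to a question about two reflections.

Continuing orbits towards tangent lines is an idea of [18], [8], [7], [4]. Equation (1) below is Berger's equation for caustics [2], in the projective form found by Fierobe [4], [5]. Lemma 2.3 adapts a standard argument from group theory and stability theory.

The paper is structured as follows. Section 1 studies one and two reflections of tangent lines. Section 2 describes billiards by differential fields. Section 3 treats chains of any length, and Section 4 proves the two theorems.

### Perspectives

Theorem 1 is deduced from a statement about complex mirrors, and there quadrics are a true exception: reflections in confocal ellipsoids commute (see [6]). We do not decide whether a real strictly convex table with several ellipsoidal pieces can have an open set of periodic orbits. The planar projective problem also remains open, since our method uses covectors of rank two, which exist only for $d\geq3$.

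## 1. Reflections of tangent lines

In this section all objects are complex, and $n=d-1\ge2$.

### 1.1 Models and covectors

Let $\mathbb G$ be the $2n$-dimensional variety of lines of $\mathbb{CP}^d$. In an affine chart a line is $\{(s,a+sb)\}$ with $a,b\in\mathbb C^n$. The *star* of a point is the set of lines through it.

A covector at $\ell\in\mathbb G$ is a linear form in $(\delta a,\delta b)$, that is, a $2\times n$ matrix. It has rank one exactly when it is of the form $\delta\ell\mapsto H(\delta p)$, for a point $p\in\ell$ and a hyperplane $H\supset\ell$. We then denote it by $(p,H)$ and call $p$ its *focus*. A non-zero covector vanishes on the star of $p$ if and only if it has rank one and focus $p$.

A point of $\ell$ is *focal* for a family of lines containing $\ell$ if it is the focus of a covector conormal to the family. If the generic line of a family meets a reduced hypersurface at a multiple point, that point is focal. Indeed it moves either in a tangent hyperplane containing the line, or in the singular locus.

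**Definition 1.1.** A *model* is a germ of analytic hypersurface $M$ at an ordinary point, with an analytic field $L$ of transverse lines. It is *algebraic* if $M$ lies in an irreducible algebraic hypersurface $N$, called the hypersurface of the model, and *transcendental* otherwise. The field $L$ is never assumed to be algebraic.

Such an $N$ has degree $e\geq3$. Its tangent lines form an irreducible hypersurface $\Sigma_N\subset\mathbb G$, with conormal $(p,T_pN)$. The discriminant $\Delta_N(\ell)$ of the equation of $N$ restricted to $\ell$ vanishes to order one along $\Sigma_N$.

For a transcendental model, let $W$ be the Zariski closure of the set of pairs $(p,T_pM)$. Every hyperplane occurs in a pair of $W$, and every line carries a covector $(p,H)\in W$. Otherwise the tangent hyperplanes or the tangent lines of $M$ would form an algebraic hypersurface, and $M$, which is recovered from its conormals, would be algebraic.

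**Lemma 1.2.** *Let $N$ be the hypersurface of a model. Suppose that the lines of an irreducible family of dimension at least $2n-1$ meet $N$ at a point of multiplicity at least $e-1$. Then $e=3$, the family is $\Sigma_N$, and the multiplicity is generically $2$.*

*Proof.* This is clear if the multiple point is a generic point of $N$. Otherwise the family consists of all lines meeting a variety $Z$ of dimension $n-1$, along which $N$ has multiplicity at least $e-1$. A generic plane section of $N$ is irreducible, so it has only one such point, and $Z$ is linear. The hyperplanes through $Z$ then sweep $N$ by linear spaces of dimension $n-1$. This gives $f_2$ and $f_3$ a common factor. ∎

### 1.2 Two results of Berger type

Let $\ell$ be transverse to a model $M$ at $y$. Reflection is a local biholomorphism of $\mathbb G$, so it acts on covectors. We determine when the image of $(p,H)$ has rank one.

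Use homogeneous coordinates. Let $H_y$ be the tangent hyperplane, and let $q\in L(y)$ satisfy $H_y(q)=1$. The reflection is induced by $R=1-2q\otimes H_y$. Write $p=\mu q+\xi+cy$ with $\xi$ tangent to $M$, and let $\eta$ be the restriction of $H$ to $T_yM$. With $\tilde p=Rp$ and $\tilde H=H\circ R$, differentiation gives
$$H(\delta p)=\tilde H(\delta\tilde p)+2\big(\mu\,\eta(S\delta y)+H(q)\,\mathrm{II}(\delta y,\xi)\big).$$
Here $S\delta y$ is the tangential part of $\delta q$, and $\mathrm{II}$ is the second fundamental form.

On the star of $y$ the reflected covector is given by $\tilde H$. So it has rank one if and only if the last bracket, as a linear form in $\delta y$, is a multiple of $\eta$. Use $\mathrm{II}$ as a scalar product, and let $B$ be the adjoint of $S$. This condition and the equation $H(p)=0$ read
$$\mu B\eta+H(q)\,\xi\in\mathbb C\eta,\qquad \mu H(q)+\eta\cdot\xi=0.\tag{1}$$

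**Proposition 1.3.** *Let $N$ be the hypersurface of a model, and let $M$ be any model. Consider a hypersurface of pairs $(y,\ell)$ which projects onto an open subset of $M$, with $\ell$ transverse to $M$ at $y$ and tangent to $N$. Then $(p,T_pN)$ is generically reflected into a covector of rank two.*

*Proof.* Suppose that (1) holds identically. For fixed $y$, the hyperplanes $H=T_pN$ form a piece $U_y$ of the section of the dual hypersurface $N^*$ by the hyperplane $y^\perp$. Along $U_y$ we have $dH(p)=0$.

If $H(q)$ vanished on $U_y$, this equation would give $\xi=0$, and all our lines through $y$ would equal $L(y)$. So we can normalize $\mu=1$ and $H(q)=-1$. Then $U_y$ is a hypersurface in the space of the $\eta$, on which
$$\xi=B\eta-\lambda\eta,\qquad \xi\cdot\eta=1,\qquad\xi\cdot d\eta=0$$
for an algebraic function $\lambda$. Differentiating the second equation yields
$$d\lambda=\frac{(B^{\mathsf T}-B)\eta\cdot d\eta}{\eta\cdot\eta}.$$

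The right side is a rational form on $\mathbb{CP}^{n-1}$, and $U_y$ projects onto an open subset of this space because $\xi\cdot\eta\neq0$. On a generic line the form has non-zero residues, unless $B$ is symmetric. The differential of an algebraic function has no residues, so $\lambda$ is constant. Hence $U_y$ lies in a quadric
$$Q_y=\{B\eta\cdot\eta-\lambda\,\eta\cdot\eta=1\}\subset y^\perp,$$
which does not contain $H_y$. This quadric is smooth. Indeed $y^\perp$ cuts the tangent space of $N^*$ along the generic hyperplane $\ell^\perp$, so $U_y$ has a non-degenerate second fundamental form.

Consider the triples $(y,H,y')$ with $H\in Q_y$, $H(y')=0$ and $y'\in M$ close to $y$. They form a connected manifold, since $H\ne H_y$. The condition $H\in Q_{y'}$ holds on the open subset where $H\in U_y$, hence everywhere. Therefore $Q_y\cap y'^\perp=Q_{y'}\cap y^\perp$.

Now cut by a generic $3$-plane meeting $U_y$. We obtain smooth conics, any two of which meet in two points varying with the conics. Three general conics lie on a quadric surface, because their six common points and one more point of each impose nine conditions. A fourth conic meets this surface in six points, so it lies on it. The conics cover an open subset of the section of $N^*$. Thus $N^*$ is a quadric, and so is $N$, a contradiction. ∎

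**Proposition 1.4.** *Let $W$ be associated with a transcendental model, and let $M$ be any model. It is impossible that, for generic $(y,\ell)$, all the covectors $(p,H)\in W$ at $\ell$ are reflected into covectors of rank one.*

*Proof.* Suppose the contrary. Write $M$ as the graph
$$t=f(w)=\tfrac12\,w\cdot w+\tfrac16\,C(w,w,w)+\cdots,$$
with $L(0)$ vertical. Let $H=\{t=\varepsilon^2/2\}$ and choose $p$ with $(p,H)\in W$. The section $M\cap H$ has points $w=\varepsilon v$ with $v\cdot v=1+O(\varepsilon)$.

Near these points the section is not a cone, and neither are nearby sections. So for generic nearby pairs of $W$, the lines $py$ are generic and transverse to $M$. By continuity, (1) holds for our pair $(p,H)$ and all these points $y$.

The vector corresponding to $\eta$ is
$$\nu=(\operatorname{Hess}f)^{-1}\nabla f=w-\tfrac12C(w,w,\cdot)+O(\varepsilon^3).$$
Since $H(q)=1+O(\varepsilon^2)$, the solutions of (1) are the multiples of a single one, with $\mu=O(\varepsilon^2)$ and $\xi=\nu+O(\varepsilon^3)$. So $p$ lies on a line of $H$ through $w$ with direction $\nu+O(\varepsilon^3)$. This line passes through $\frac12\varepsilon^2C(v,v,\cdot)+O(\varepsilon^3)$, in the direction $v+O(\varepsilon)$.

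Two choices of $v$ show that $p=O(\varepsilon^2)$. Let $c$ be a limit value of $2p/\varepsilon^2$. Then $C(v,v,\cdot)-c\in\mathbb Cv$ whenever $v\cdot v=1$. By homogeneity,
$$C(v,v,\cdot)\wedge v=(v\cdot v)\,c\wedge v\quad\text{for all }v.$$
Hence $C(v,v,v)=0$ whenever $v\cdot v=0$, and the origin is not ordinary. ∎

### 1.3 Lines close to a mirror

A tangent line with direction $u$ is *asymptotic* if $\mathrm{II}(u,u)=0$.

**Lemma 1.5.** *In each component of the family of asymptotic lines of a model, the generic line has no focal point other than its point of tangency $y$.*

*Proof.* Let $p\neq y$ be a point of the line. Varying $u$ with $y$ fixed moves $p$ in all directions of $u^\perp$.

Next move $y$ in the direction $u$. The direction of the line then varies by a tangent vector $u'$ with $2\,\mathrm{II}(u,u')=-C(u,u,u)$. This is non-zero for generic $u$, because $y$ is ordinary. So $p$ moves in all directions tangent to $M$ at $y$.

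Finally, a variation with $\mathrm{II}(\delta y,u)\ne0$ moves $p$ out of the tangent hyperplane. ∎

View $M$ as a graph. A *short chord* joins the points over $w$ and $w+tu$, where $u$ is a non-asymptotic direction and $t$ is small. We use $(w,[u],t)$ as coordinates, so that $\{t=0\}$ consists of tangent lines. Reflection at the second end produces the next short chord. This defines a holomorphic map $\beta$, which is the identity on $\{t=0\}$ and satisfies $t\circ\beta=t+O(t^2)$.

The operator $\beta^*-1$ raises the order in $t$. The binomial formula therefore gives, for every holomorphic $g$:
$$\text{each coefficient of the expansion of } g\circ\beta^r \text{ in powers of } t \text{ is a polynomial in } r.\tag{2}$$

**Proposition 1.6.** *Let $N$ be the hypersurface of a model, and let $M$ be a model not contained in $N$. There is a hypersurface of short chords $yy'$ of $M$ such that:*

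- *both $y$ and $y'$ describe open subsets of $M$;*
- *the reflection of the chord at $y$ belongs to $\Sigma_N$;*
- *its reflection at $y'$ generically satisfies $\Delta_N\ne0$.*

*Proof.* The tangent lines at $y$ form a projective space of dimension $n-1\geq1$, which must meet $\Sigma_N$. So there is a family $\Lambda$ of common tangents, of dimension at least $2n-2$, for which $y$ is generic in $M$.

Its lines have the conormals $(y,H_y)$ and $(p,H)$, where $(p,H)$ belongs to the closure of the set of pairs $(p,T_pN)$. We have $p\neq y$, and $H\neq H_y$ by biduality. By Lemma 1.5 the generic line of $\Lambda$ is not asymptotic for $M$. So $\Lambda$ has codimension two in $\mathbb G$, these two covectors span its conormal space, and its only focal points are $y$ and $p$.

A fiber of the map $\ell\mapsto(p,H)$ cannot be open in the set $\{p\in\ell\subset H\}$, since $(y,H_y)$ does not vanish on that set. The fibers thus have dimension at most $n-2$, and $p$ is generic in $N$. By Lemma 1.5 applied to $N$, the tangency at $p$ is simple, and $p$ is the only multiple point of $\ell\cap N$.

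Let $g$ be $\Delta_N$, viewed as a function of the short chord near a generic line of $\Lambda$. By the above, $\{g=0\}$ is smooth, consists of lines of $\Sigma_N$, and meets $\{t=0\}$ transversally along $\Lambda$. We take the hypersurface $\beta(\{g=0\})$. It has the first two properties.

If it failed to have the third, $\beta^2$ would preserve $\{g=0\}$. Then $g\circ\beta^r$ would vanish on $\{g=0\}$ for all even $r$, and by (2) also for $r=1$. So tangent lines of $N$ would be reflected into tangent lines of $N$, contradicting Proposition 1.3. ∎

## 2. Billiards and differential fields

In this section we replace a family of orbits by the field generated by the jets of its mirrors. Hypersurfaces in the family become valuations.

### 2.1 Screens and mirrors

We consider fields containing $\mathbb C$, with $2n$ commuting $\mathbb C$-linear derivations. We write $df$ for the vector of derivatives of $f$. The word *independent* means algebraically independent.

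A line $\ell$ defined over such a field is *moving* if $da,db$ form a basis. The derivations $\partial/\partial a,\partial/\partial b$ can then replace the given ones. Put $F(\ell)=\mathbb C(a,b)$. A *differential subfield* is a subfield containing some $F(\ell)$ and stable under the corresponding derivations.

**Definition 2.1.** Let $\ell$ be a moving line.

- A *screen* on $\ell$ is a point $p\in\ell$ such that $dp$ has rank $n$. The field $I(p)$ of *functions of $p$* consists of the $f$ with $df$ in the span of $dp$.
- A *mirror* on $\ell$ is a screen $p$, together with a model and an embedding into $I(p)$ of the field generated by the coordinates of the model, its line field and all their derivatives. The embedding must send the variable point to $p$ and respect derivatives.

The image of this embedding is denoted by $K_p$. The subfield generated by $p$ and its derivatives along the mirror is the *shape* $K_p^0$. The line reflected at a mirror is again moving, and $p$ is a mirror on it.

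If $p=(s,a+sb)$, then $I(p)$ is the field of constants of the derivations
$$D_j=\partial/\partial b_j-s\,\partial/\partial a_j$$
along the star of $p$. It is stable under differentiation with respect to $n$ suitable coordinates $x$ of $p$. In particular it contains the coefficients of the tangent hyperplane of the screen.

We often use the following standard fact. If some derivations preserve a subfield $K$, their field of constants $I$ is linearly disjoint from $K$ over $K\cap I$ [12].

**Lemma 2.2.** *Let $p,y$ be mirrors at distinct points of $\ell$, and put $F=F(\ell)$.*

1. *The fields $K_p$ and $K_y$ are linearly disjoint over $\mathbb C$, and $K_pF$, $K_yF$ are independent over $F$.*
2. *If $p$ has a transcendental model, $F$ is algebraically closed in $K_pF$.*

*The same statements hold for shapes.*

*Proof.* 1) The coordinates $x$ of $p$ and those of $y$ together form a system of coordinates. The derivations $\partial/\partial x$ kill $K_y$ and preserve $K_p$, in which their constants are $\mathbb C$. This gives linear disjointness. The second claim follows by counting transcendence degrees, since $K_pF=K_p(b)$ has transcendence degree $n$ over $K_p$.

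2) Let $c\in K_pF$ be algebraic over $F$. Take a copy $p'$ of $p$, independent from it over the algebraic closure of $F$. Then $p'\ne p$. By 1),
$$c\in K_p\,\mathbb C(p')\cap\mathbb C(p)\,K_{p'}=\mathbb C(p,p').$$
This field is purely transcendental over $F$, so $c\in F$. ∎

By 2), a transcendental mirror or shape can be adjoined independently to a given field in only one way, up to isomorphism.

We work in a saturated differentially closed field $\mathcal U$ of cardinality greater than the continuum, for the derivations of a chosen moving line [12], [13]. Subfields of cardinality at most the continuum are called *small*. Small differential extensions of small subfields embed in $\mathcal U$, and isomorphisms between small differential subfields extend to automorphisms. A small differential subfield is the fixed field of its stabilizer. Our statements on independence and on Galois groups do not depend on the line chosen to define $\mathcal U$.

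Let $\mathcal S(\ell)$ be the field generated by $F(\ell)$ and the functions of *all* screens on $\ell$. It is preserved by every automorphism fixing $\ell$.

**Lemma 2.3.** *Let $F(\ell)\subset C\subset T\subset K$ be small differential fields, and put $\mathcal S=\mathcal S(\ell)$.*

1. *The fields $K$ and $C\mathcal S$ are linearly disjoint over $E=K\cap C\mathcal S$.*
2. *Let $h$ be an automorphism fixing $E$. Every $c\in K\cap T\mathcal S$ lies in the differential field generated by $T$, $h(T)$ and $h(c)$.*

*Proof.* 1) Take a shortest linear relation over $C\mathcal S$ between given elements of $K$, with one coefficient equal to $1$. Automorphisms fixing $K$ preserve $C\mathcal S$, so they fix all the coefficients. These therefore lie in $E$.

2) The field $h(K)$ is also linearly disjoint from $C\mathcal S$ over $E$. Hence a polynomial over $\mathcal S$ vanishes at a tuple of $K$ if and only if it vanishes at the image of this tuple under $h$.

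Write $c=\Phi(t,w)$, with $\Phi$ rational and with tuples $t$ in $T$ and $w$ in $\mathcal S$. Then $h(c)=\Phi(h(t),w)$. Let $\tau$ be an automorphism fixing $T$, $h(T)$ and $h(c)$. We get $h(c)=\Phi(h(t),\tau w)$, where $\tau w$ is again in $\mathcal S$. Consequently $c=\Phi(t,\tau w)=\tau c$. ∎

### 2.2 Regular valuations

Let $v$ be a discrete valuation of a differential field, trivial on $\mathbb C$, with ring $O$ and uniformizer $\pi$. Bars denote reductions modulo $\pi$. An extension of $v$ is *unramified* if $\pi$ remains a uniformizer.

We say that $v$ is *regular* for a moving line $\ell$ if, in a chart where $a,b\in O$, the derivations $\partial/\partial a,\partial/\partial b$ preserve $O$ and $\alpha=\overline{d\pi}$ is non-zero. We call $\alpha$ the *covector* of $v$ at $\ell$. The residue field inherits $2n-1$ derivations, so $\bar\ell$ is a generic point of $\mathbb G$ or of a hypersurface of $\mathbb G$.

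We say that $v$ is *transverse* at a screen $p$ if it is trivial on the functions of $p$ and $\bar\ell$ is not contained in the reduced tangent hyperplane.

**Lemma 2.4.** *Let $I$ be the field of constants of some derivations preserving a subfield $K$. A discrete valuation of $K$ which is trivial on $K\cap I$ has an unramified extension to $KI$ which is trivial on $I$.*

*Proof.* By linear disjointness, $KI$ is an extension of constants in characteristic zero. The new valuation ring is a localization of $O\otimes_{K\cap I}I$. ∎

**Proposition 2.5.** *Let $v$ be a valuation of $K$, regular for $\ell$ with covector $\alpha$. Let $p$ be a screen on $\ell$.*

1. *Suppose that $p$ is algebraic over $K$. Every extension of $v$ to $K(p)$ for which $\bar p$ is not a focus of $\alpha$ extends to $KI(p)$, and the result is unramified over $K$ and transverse at $p$.*
2. *Suppose that $p$ is transcendental over $K$. Then $v$ has an unramified extension to $KI(p)$. It is transverse at $p$ if $p$ is a mirror or if $\alpha$ has rank two.*

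*These transverse extensions are regular for $\ell$. If $p$ is a mirror, they are also regular for the reflected line.*

*Proof.* Choose the chart so that $s$ is integral. Let $H=(H_0,H')$ be the tangent hyperplane of the screen, with one coefficient equal to $1$, and put $\theta=H_0+H'\cdot b$. Then
$$\theta\,ds=-H'\cdot(da+s\,db),\qquad D_j\theta=H'_j.\tag{3}$$
For a valuation trivial on $I(p)$, transversality means that $\theta$ is a unit.

1) Normalize the extension to have value group $\mathbb Z$, and put $m=v(\pi)$. The completion is obtained from an unramified extension by adjoining an $m$-th root of a uniformizer. So for every $f\neq0$,
$$\frac{df}f=\frac{v(f)}m\,\frac{d\pi}\pi+(\text{terms of valuation}>-m).$$
Some $D_j\pi$ is a unit, since $\bar p$ is not a focus. Hence $v(D_jf)=v(f)-m$ whenever $v(f)\neq0$. It follows that $v$ is trivial on $J=K(p)\cap I(p)$, and then, by (3), that $\theta$ is a unit.

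The ring $O[J,1/\theta]$ consists of integral elements and has fraction field $K(p)$. By (3) it is stable under $\partial/\partial a,\partial/\partial b$. Differentiation lowers a positive valuation by exactly $m$, so all valuations in this ring are multiples of $m$. Thus $m=1$, and Lemma 2.4 applies.

2) Use the Gauss valuation on $K(s)$. The $D_j$ preserve its ring, and some $D_j\pi$ is a unit because $\bar s$ is transcendental. So it is trivial on $K(s)\cap I(p)$, and Lemma 2.4 applies. The new ring is stable under the derivations of the coordinates $(x,b)$.

Suppose that $v(\theta)>0$. By (3), $\theta$ is then a uniformizer, and $v$ restricts on $I(p)(b)$ to the order along $\{\theta=0\}$. Moreover $\overline{d\theta}$ is proportional to the pull-back of $\alpha$. Sliding $p$ along $\bar\ell$ with $b$ fixed does not move the line, so it annihilates $\overline{d\theta}$. This says that $\mathrm{II}$ vanishes on the generic tangent direction. So $H$ is constant and $p$ is not a mirror. Then $\alpha$ vanishes on all variations of $\bar\ell$ inside $H$, so it has rank one.

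Finally, when $\theta$ is a unit, (3) shows that the change of coordinates between $(a,b)$ and $(x,b)$ is invertible over the valuation ring. Reflection acts on the star linearly over $K_p$ and preserves transversality. This proves the statements on regularity. ∎

**Remark 2.6.** Suppose that $v$ is regular, transverse at a mirror $y$, and that $\bar\ell\in\Sigma_N$. Its restriction to $K_y(b)$ is the order along a component of the cone of lines of $\Sigma_N$ through $y$. By Proposition 1.3, the covector of $v$ at the reflected line has rank two.

### 2.3 Valuations attached to an algebraic hypersurface

In this subsection $N$ is the hypersurface of a model. Recall that a normal subgroup of a symmetric group which contains an odd permutation is the whole group.

**Lemma 2.7.** *Let $y$ be a mirror on $\ell$, and put $F=F(\ell)$.*

1. *The Galois group of $(\ell\cap N)\smallsetminus\{y\}$ over $K_yF$ is the full symmetric group.*
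2. *Suppose that $y\notin N$, and let $y'$ be a mirror with the same model at another point of $\ell$. Then the same holds over $K_yK_{y'}$.*

*Proof.* Over $F$, the group of $\ell\cap N$ is the full symmetric group, by the uniform position theorem [1, Chapter III]. If the model of $y$ is transcendental, both statements follow from Lemma 2.2.

Suppose that the model has a hypersurface $N'\neq N$. The field generated by $F$ and the functions of all points of $\ell\cap N'$ is invariant under the automorphisms fixing $F$. So the Galois group over it is a normal subgroup. The order along $\Sigma_N$ is a regular valuation of $F$ whose focus is not on $N'$. By Proposition 2.5 it extends to this field without ramification. Hence $\Delta_N$ is not a square there, and the group is full.

If $y\in N$, apply the same argument to $I(y)F$ over $F(y)$. Choose the extension of the valuation so that $\bar y$ is a simple point of $\bar\ell\cap N$. The discriminant of the other $e-1$ points equals $\Delta_N$ up to a square. ∎

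**Proposition 2.8.** *Let $y,y'$ be mirrors at distinct points of a moving line, and let $\ell,\ell'$ be its reflections at $y$ and $y'$.*

1. *If $y,y'$ have the same model, then $K_yK_{y'}$ has a regular valuation, transverse at both, with $\bar\ell\in\Sigma_N$ and $\Delta_N(\bar\ell')\neq0$.*
2. *If both models lie in the same cubic hypersurface $N_0$, then every regular valuation transverse at both, with $\bar\ell\in\Sigma_{N_0}$, satisfies $\Delta_N(\bar\ell')\ne0$.*

*Proof.* In 1), if the model is not contained in $N$, Lemma 2.2 identifies $K_yK_{y'}$ with a field of functions of short chords. We take the order along the hypersurface of Proposition 1.6. In the remaining cases both models lie in one hypersurface $N_0$, which equals $N$ in 1).

**A computation near an asymptotic line.** Write $N_0$ as a graph at $y$. The line through $y$ with direction $(u,\kappa)$ meets it at the roots of
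$$-\kappa s+f_2(u)s^2+f_3(u)s^3+\cdots.$$
This line is tangent at $s=\varepsilon$ when
$$f_2(u)=-2f_3(u)\varepsilon+O(\varepsilon^2),\qquad\kappa=-f_3(u)\varepsilon^2+O(\varepsilon^3).$$
These equations define a branch $\Gamma$ of the cone of lines through $y$ tangent elsewhere. As $\varepsilon\to0$ it tends to a generic asymptotic line, where $f_3(u)\neq0$. If $N_0$ is a cubic, every component of this cone contains such a branch. Indeed it meets $\{\kappa=0\}$, and can do so only where $f_2(u)=0$.

For $s=O(\varepsilon)$, the leading part of the equation along a line of $\Gamma$ is $s(s-\varepsilon)^2$. Consider a reflection at a root $s_1$, whose transverse line stays away from the tangent hyperplane as $\varepsilon\to0$. It changes the direction by $O(\varepsilon^2)$ and reverses the derivative of the equation at $s_1$. So it acts on leading parts by
$$(s-s_1)\,Q(s)\longmapsto(s-s_1)\,\big(Q(s)-2Q(s_1)\big).$$

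The reflection at $y$ gives the roots $0$ and $(1\pm\sqrt2)\varepsilon$. A second reflection, at $(1\pm\sqrt2)\varepsilon$, gives a quadratic factor which does not vanish at that root and has discriminant $(35\pm14\sqrt2)\varepsilon^2$. So the three intersections of the resulting line with $N_0$ near $y$ are simple. By Lemma 1.5, the limit line has no other multiple intersection with $N_0\cup N$. Thus $\Delta_N\neq0$ on the twice reflected line.

**Application to valuations.** In 2), $\bar\ell$ is a generic point over $K_y$ of a component containing a branch $\Gamma$, and $\bar y'$ is one of the two points found above. In 1) we can arrange this. Start from the order along such a component on $K_yF(\ell)$. By Remark 2.6, Lemma 2.7 and Proposition 2.5, it extends transversally to $K_{y'}$ with $\bar y'$ any prescribed intersection point other than $\bar y$.

It remains to check the condition on the transverse line at $y'$. The subfield $k_1=K_y(\bar\ell,\bar y')$ of the residue field is a field of meromorphic functions of $y$ and of the line of $\Gamma$. Let $\nu$ be the order along $\{\varepsilon=0\}$.

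Consider the derivations of the residue field which fix $\bar y'$. They preserve $k_1$ and kill $K_{y'}$. Their constants in $k_1$ are functions of $\bar y'$. On $\{\varepsilon=0\}$ the point $\bar y'$ equals $y$ and describes an open subset of $N_0$, so $\nu$ is trivial on these constants. By Lemma 2.4, $\nu$ extends trivially to $K_{y'}$. Hence $L(y')$ remains transverse modulo $\nu$, and the computation applies. ∎

### 2.4 Valuations attached to a transcendental mirror

**Proposition 2.9.** *Let $p$ be a transcendental mirror on $\ell$, let $K$ be $K_p$ or $K_p^0$, and put $F=F(\ell)$. Let $T\supset F$ be a small differential field, independent from $KF$ over $F$, and let $\lambda$ be a moving line over $T$. Let $V$ be a small differential field generated over $T$ by functions of finitely many screens on $\lambda$. Suppose that $KT$ and $V$ are not independent over $T$. Then:*

1. *every covector of $W$ at $\ell$ has rank one when written in the coordinates of $\lambda$;*
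2. *if there is only one screen, it is algebraic over $KT$.*

*Proof.* Adjoin a copy $K'$ of $K$, at a point $p'\in\ell$, independent from $KV$ over $F$. By Lemma 2.2, $P=KK'$ is a field of functions of short chords $pp'$ of the model. Let $\tau$ exchange the two ends, and put $t=s(p)-s(p')$, so that $P=P^\tau(t)$.

Elements of $P^\tau$ are meromorphic functions of $\ell$ near a generic tangent line. The order along the hypersurface of tangent lines is a regular valuation of $P^\tau$, with uniformizer $t^2$. It is trivial on $F$, and its covector is the generic covector of $W$ at $\ell$. If $k$ is its residue field, each minimal prime of the reduced ring $k\otimes_FT$ gives an extension to $P^\tau T$. These extensions are trivial on $T$, unramified, and regular for both $\ell$ and $\lambda$.

Suppose that 1) or 2) fails. In the first case one of these extensions has a covector of rank two at $\lambda$. In the second case the screen is transcendental over $PT$. In both cases Proposition 2.5 gives an unramified extension to $P^\tau V$. So $t\notin P^\tau V$, and $\tau$ extends to an automorphism of $PV$ fixing $V$.

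In the space of Kähler differentials of $PV$ over $T$, let $\Omega_K,\Omega_{K'},\Omega_V$ be the spans of the differentials of the three fields. By the choice of $K'$,
$$\Omega_V\cap(\Omega_K\oplus\Omega_{K'})=\Omega_V\cap\Omega_K.$$
The left side is stable under $\tau$, which exchanges $\Omega_K$ and $\Omega_{K'}$. So it is zero. This means that $KT$ and $V$ are independent over $T$, a contradiction. ∎

## 3. Chains of mirrors

This section contains the main step, which is a statement about any number of reflections.

**Definition 3.1.** A *chain* of length $r\geq1$ consists of mirrors $p_0,\dots,p_r$ and moving lines $\ell_0,\dots,\ell_r$ such that, for $1\le i\le r$:

- $p_{i-1}$ and $p_i$ are mirrors at distinct points of $\ell_{i-1}$;
- $\ell_i$ is the reflection of $\ell_{i-1}$ at $p_i$.

We write $K_i=K_{p_i}$ and $\mathcal S_i=\mathcal S(\ell_i)$.

**Theorem 3.2.** *Every chain has the following properties.*

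1. *If the model of $p_0$ is transcendental, then $K_0F(\ell_0)$ is independent from $\mathcal S_1\cdots\mathcal S_r$ over $F(\ell_0)$.*
2. *If it is algebraic, with hypersurface $N$, then the Galois group of $(\ell_0\cap N)\smallsetminus\{p_1\}$ over $K_1\cdots K_r\mathcal S_r$ is the full symmetric group.*

*In particular, $p_0$ is not defined over $K_1\cdots K_r\mathcal S_r$.*

We prove both statements together by induction on $r$, working in $\mathcal U$ with the derivations of $\ell_r$. For $r\ge2$ we put
$$y=p_1,\qquad C=K_2\cdots K_rF(\ell_r).$$
The lines $\ell_1,\dots,\ell_r$ are defined over $C$. By the induction hypothesis for the chain $p_1,\dots,p_r$, the point $y$ is not defined over $C\mathcal S_r$.

So whenever we use Lemma 2.3 with a field $K\supset K_1C$, we can choose $h$ with $y'=h(y)\neq y$. Then $y'$ is a mirror on $\ell_1$ with the same model as $y$, and it reflects $\ell_1$ into $h(\ell_0)$. The automorphism $h$ preserves $\mathcal S_1,\dots,\mathcal S_r$.

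### 3.1 Proof of Theorem 3.2: transcendental case

For $r=1$, apply Proposition 2.9 with $T=K_1F(\ell_0)$, which is allowed by Lemma 2.2. A dependence on $\mathcal S_1$ would contradict Proposition 1.4.

Let $r\geq2$, and suppose that the statement fails.

**Reduction to two reflections.** There is a small differential field $T$, with $K_1C\subset T\subset\mathcal S_1\cdots\mathcal S_{r-1}$, such that $K_0T$ and $T\mathcal S_r$ are not independent over $T$. By Lemma 2.3 1), their intersection contains an element $c$ transcendental over $T$. Apply Lemma 2.3 2) with $K=K_0T$, and then replace $T$ by $T\,h(T)$. We obtain
$$c\in K_0T\cap K_{\hat p}T,\qquad\text{where }\hat p=h(p_0).$$
By the induction hypothesis, each of the mirrors $p_0,\hat p$ is independent from $T$ over the field of its line. Also $c$ is still transcendental over $T$. So the two mirrors are dependent over $T$.

By Proposition 2.9 2), $\hat p$ is algebraic over $K_0T$. Hence the shape of $\hat p$ and $K_0$ are dependent over $T$. The same proposition, applied to this shape, shows that
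$$\text{the shape }K^0_{p_0}\text{ is algebraic over }K^0_{\hat p}\,T.\tag{4}$$

**Iteration along the mirror.** Consider a generic orbit of short chords $\lambda_j=y_jy_{j+1}$ in the model of $y$. By Lemma 2.2, each pair $(y_{2j+1},y_{2j+2})$ generates a copy of $K_yK_{y'}$, in which $\ell_0$ and $h(\ell_0)$ correspond to $\lambda_{2j}$ and $\lambda_{2j+2}$. Let $T'$ be a small differential field containing this orbit and a copy of $T$ over each of these pairs.

Copy the relation (4) independently from $T'$ over the $j$-th copy of $T$. Recall that an independent shape is unique up to isomorphism over $T'$. It follows that every copy of the shape of $p_0$ on $\lambda_{2j}$ which is independent from $T'$ is algebraic over $T'$ and a similar copy on $\lambda_{2j+2}$.

Composing these relations, we find that a copy on $\lambda_0$ is algebraic over $T'$ and a copy on $\lambda_{2j}$, for every $j$. By Proposition 2.9 1), the covectors of $W$ at $\lambda_0$ have rank one at every $\lambda_{2j}$.

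**Interpolation.** Let $J_j$ be the Jacobian matrix of $\lambda_j$ with respect to the coordinates of the first chord. A covector $\alpha$ at $\lambda_0$ becomes at $\lambda_j$ a multiple of $\alpha J_0\operatorname{adj}(J_j)$. Fix one of its $2\times2$ minors, and view it as a quadratic form $Q_j$ in $\alpha$.

By (2), the coefficients of $Q_j$ are series in $t$ whose terms are polynomials in $j$. A linear functional, over the field of Laurent series in $t$, which kills all the $Q_{2j}$ therefore kills $Q_1$. So $Q_1$ is a linear combination of the $Q_{2j}$. Hence the covectors of $W$ have rank one at $\lambda_1$, which contradicts Proposition 1.4. ∎

### 3.2 Proof of Theorem 3.2: algebraic case

The Galois group over $K_1\cdots K_rF(\ell_r)$ is full, by Lemma 2.7 if $r=1$ and by the induction hypothesis otherwise. The group over $K_1\cdots K_r\mathcal S_r$ is a normal subgroup of it. It thus suffices to show that $\Delta=\Delta_N(\ell_0)$ is not a square in $K_1\cdots K_r\mathcal S_r$.

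For $r=1$, take the order along $\Sigma_N$ on $F(\ell_0)$. By Proposition 2.5 it extends transversally to $K_1F(\ell_0)$; if $p_1\in N$, we choose $\bar p_1$ to be a simple intersection point. By Remark 2.6 its covector at $\ell_1$ has rank two. So it extends without ramification to the functions of any finite number of screens on $\ell_1$. Since $v(\Delta)=1$, the element $\Delta$ is not a square in $\mathcal S_1$.

Let $r\geq2$, and suppose that $\sqrt\Delta\in K_1C\mathcal S_r$. Lemma 2.3 gives
$$\sqrt\Delta\in K_yK_{y'}C\big(\sqrt{\Delta'}\big),\qquad\Delta'=h(\Delta).\tag{5}$$
By Proposition 2.8 1), the field $K_yK_{y'}$ has a regular valuation $v$, transverse at $y$ and $y'$, with $v(\Delta)=1$ and $v(\Delta')=0$. Its covector at $\ell_1$ has rank two. We will extend $v$ to $K_yK_{y'}C$ without ramification, which contradicts (5).

We adjoin $K_i$ for $i=2,\dots,r$ in turn, and require at each step that:

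- **(a)** $v$ is unramified and transverse at $p_i$, hence regular for $\ell_i$;
- **(b)** if the model of $p_i$ lies in a cubic $N_i$, then $\bar\ell_i\notin\Sigma_{N_i}$.

Let $K=K_{y'}K_1\cdots K_{i-1}$ be the field already treated. When the model of $p_i$ is algebraic, let $N_i$ be its hypersurface.

**The conjugates of $p_i$.** For $i\geq3$, apply the induction hypothesis to the reversed chain $p_i,p_{i-1},\dots,p_2$. Its last line is $\ell_1$, and $K_yK_{y'}\subset\mathcal S_1$. Hence one of the following holds:

- $p_i$ is transcendental over $K$;
- the conjugates of $p_i$ over $K$ are all the points of $(\ell_{i-1}\cap N_i)\smallsetminus\{p_{i-1}\}$.

For $i=2$, the second alternative holds by Lemma 2.7 2) whenever the model of $p_2$ is algebraic and $y\notin N_2$.

**Condition (a).** If $i=2$, the covector has rank two, so Proposition 2.5 applies. It also applies if $p_i$ is transcendental over $K$.

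In the remaining case we need a conjugate of $p_i$ which does not reduce to a focus of the covector. If there were none, $\bar\ell_{i-1}$ would meet $N_i$ at the focus with multiplicity at least $\deg N_i-1$. By Lemma 1.2, $N_i$ would be a cubic, $\bar\ell_{i-1}$ would be tangent to it, and $p_i$ would have only two conjugates. So $p_{i-1}\in N_i$, which contradicts condition (b) at step $i-1$.

**Condition (b).** Suppose that $N_i$ is a cubic and that the extension just chosen has $\bar\ell_i\in\Sigma_{N_i}$.

This cannot happen when $i=2$ and $y\in N_2$. Indeed Proposition 2.8 2), applied to the mirrors $p_2$ and $y$, would give $v(\Delta)=0$.

In all other cases, the mirror $p_i$ has a conjugate $p_i'$ over $K$ at a different point. By Remark 2.6 the covector at $\ell_{i-1}$ has rank two, so $v$ also extends transversally to $K_{p'_i}$. By Proposition 2.8 2), the line reflected at $p'_i$ does not reduce to a tangent line of $N_i$. Restrict the valuation to $KK_{p_i'}$, and transport it to $KK_i$ by the conjugation. It satisfies (a) and (b).

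This completes the extension of $v$, and the proof of Theorem 3.2. ∎

## 4. Periodic orbits of projective billiards

### 4.1 Proof of Theorem 1

Near a periodic orbit, the vertices $p_0,\dots,p_{k-1}$ and their transverse lines are smooth functions of the first line $\ell_0$. Nearby periodic orbits are the fixed points of the composition of the $k$ reflections. Countably many such neighborhoods cover all periodic orbits.

Suppose that the orbits with ordinary vertices have positive measure, and choose a density point among them. A smooth function vanishing on a set is flat at the density points of this set. So the Taylor series at our point form a closed billiard polygon over the field of formal series in $2n$ variables.

The coordinates of its lines, vertices and transverse lines generate a finitely generated differential field over $\mathbb Q$. By Seidenberg's theorem [16], any such field embeds in the field of meromorphic functions on a domain of $\mathbb C^{2n}$. The following properties are expressed by differential equations and inequations, so the embedding preserves them:

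- the lines are moving, and consecutive vertices are distinct;
- each $dp_i$ has rank $n$, and the transverse line is a function of $p_i$;
- the reflection law holds;
- the vertices are ordinary.

Near a generic point of the domain, the vertices therefore describe models, and $p_0,\dots,p_{k-1}$ form a chain. Since the polygon is closed, $p_0$ is a screen on $\ell_{k-1}$. So it is defined over $\mathcal S_{k-1}$, which contradicts Theorem 3.2. ∎

### 4.2 Proof of Theorem 2

The compact hypersurface $\partial\Omega$ has an open subset where its second fundamental form is definite.

If this subset contains an ordinary point, then by analyticity almost every point of $\partial\Omega$ is ordinary. The billiard map is a local diffeomorphism, so the orbits with a non-ordinary vertex have measure zero. Theorem 1 applies to the others.

Otherwise the Fubini–Pick cubic form vanishes on this subset. By the Pick–Berwald theorem [14], [10], the subset lies on a quadric, and by analyticity $\partial\Omega$ is an ellipsoid. Suppose that its $k$-periodic orbits have positive measure. As above we get a closed polygon over a differential field, whose vertices $p_0,p_1,\dots,p_k=p_0$ are screens on the ellipsoid.

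Describe the chord $p_{i-1}p_i$ by short-chord coordinates $(p_i,[u_i],t_i)$ based at $p_i$. On $\mathbb C(p_0,p_1)$ take the order along $\{t_1=0\}$. Suppose that it has been extended to a differential field containing the $i$-th chord, that $t_i$ is a uniformizer, and that the derivations of the $i$-th coordinates preserve the valuation ring.

The derivation $\partial/\partial t_i$ kills the functions of $p_i$, so the valuation is trivial on those which lie in our field. By Lemma 2.4 it extends trivially to $I(p_i)$. The line $L(p_i)$ then remains transverse after reduction, and the reflection law gives
$$[u_{i+1}]=[u_i]+O(t_i),\qquad p_{i+1}-p_i=p_i-p_{i-1}+O(t_i^2).$$
The change to the next coordinates has a unit Jacobian, so the construction continues. After $k-1$ steps,
$$p_k-p_0=k\,(p_1-p_0)+O(t_1^2)\neq0,$$
a contradiction. ∎
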